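\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Lattice points]{Lattice points in convex bodies: dimension four and H\"older boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a convex body in $\R^4$ with smooth boundary of nonzero Gaussian curvature we show that the lattice point remainder is $O(t^{2+14/55+\eps})$. In every dimension $d\ge4$ we also treat boundaries that are only of class $C^{2,\alpha}$. The optimal bound $O(t^{d-2})$ holds if $\alpha>2/(d-4)$, and it can fail by a power of $t$ if $\alpha<2/(d-2)$. For $d=5$ and $\alpha=1$ we obtain $O(t^{3+1/8+\eps})$.
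\end{abstract}

\maketitle

\section{Introduction}

In this paper a \emph{body} is a compact convex set $\B\subset\R^d$ that has the origin in its interior and whose boundary is of class $C^2$ with nowhere vanishing Gaussian curvature. We study the remainder
\[
P_\B(t)=\#(t\B\cap\Z^d)-\vol(\B)t^d,\qquad t\ge1,
\]
and look for bounds $P_\B(t)=O(t^{d-2+\beta})$. The ball shows that $\beta$ cannot be negative. For $d\ge3$ and $C^\infty$ boundaries every $\beta>0$ is conjectured to be admissible. For ellipsoids $\beta=0$ was reached by Bentkus and G\"otze \cite{BG} when $d\ge9$ and by G\"otze \cite{Go} when $d\ge5$.

For general smooth bodies, Hlawka's value $\beta=2/(d+1)$ \cite{Hl} was lowered by Kr\"atzel and Nowak \cite{KN1,KN2}, by M\"uller \cite{Mu}, and then by Guo \cite{Guo}, who obtained $73/158$ for $d=3$ and
\begin{equation}\label{guo}
\beta=\frac{d^2+3d+8}{d^3+d^2+5d+4}\qquad\text{for } d\ge4.
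\end{equation}
The recent survey \cite{Sch} records Guo's exponents as the best known.

M\"uller and Guo take differences along one direction at a time. We take them in all directions at once. Some differenced phases are then degenerate, and we control their total contribution by the geometry of numbers. In dimension four we also find cancellation among the nondegenerate differences.

\begin{theorem}\label{four}
If $d=4$ and $\partial\B$ is of class $C^\infty$, then
\[
P_\B(t)=O\big(t^{2+\frac{14}{55}+\eps}\big).
\]
\end{theorem}

The first part of the method works in all dimensions and needs no third derivatives. As usual, $C^{2,\alpha}$ means that the second derivatives are H\"older continuous with exponent $\alpha$.

\begin{theorem}\label{holder}
Let $d\ge4$ and $0<\alpha\le1$, and let $\partial\B$ be of class $C^{2,\alpha}$. If $(d-4)\alpha>2$, then $P_\B(t)=O(t^{d-2})$. Otherwise
\[
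P_\B(t)=O(t^{d-2+\beta(d,\alpha)+\eps}),\qquad
\beta(d,\alpha)=\frac{2-(d-4)\alpha}{d+1+2\alpha}.
\]
\end{theorem}

The regularity required here is close to the least possible.

\begin{theorem}\label{lower}
Let $d\ge4$ and $0<\alpha<2/(d-2)$. There is a body with $C^{2,\alpha}$ boundary such that, for arbitrarily large $t$,
\[
|P_\B(t)|\ge \frac{t^{d-2+\beta_*(d,\alpha)}}{\log t},\qquad
\beta_*(d,\alpha)=\frac{2-(d-2)\alpha}{d+1+\alpha}>0.
\]
\end{theorem}

Thus $O(t^{d-2})$ holds throughout the class $C^{2,\alpha}$ when $d>4+2/\alpha$ and fails in that class when $d<2+2/\alpha$. In other words, the critical H\"older exponent is $2/d+O(1/d^2)$. For smooth bodies our exponents compare with \eqref{guo} as follows.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccc}
 & d=4&d=5&d=6&d\ge7\\ \hline
\eqref{guo}&\frac9{26}=0.346\ldots&\frac{48}{179}=0.268\ldots&\frac{31}{143}&>\frac1d\\
\text{here}&\frac{14}{55}+\eps=0.254\ldots&\frac18+\eps&\eps&0
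\end{array}
\]
We do not reach the conjectured exponent for $d=4$ or $5$, and we do not treat $d=3$. We also leave open the exact position of the critical H\"older exponent between $2/(d-2)$ and $2/(d-4)$.

Several ideas are borrowed. Bounding a quadratic exponential sum by the height of a symplectic lattice, and averaging this height over $SL_2(\R)$, is the method of G\"otze \cite{Go} and of Buterus, G\"otze, Hille and Margulis \cite{BGHM}; see also Kim and Yeon \cite{KY}. The system of inequalities for heights is due to Eskin, Margulis and Mozes \cite{EMM}. Their heights are also used to count points near a graph in \cite[Appendix B]{Nek}. Our main addition is Lemma \ref{step}, which averages over the normal direction as well and allows an arbitrary bounded perturbation of the second fundamental form. Treating the output of a B-process as a new exponential sum, as we do for Theorem \ref{four}, is the strategy of \cite{Guo}. The construction for Theorem \ref{lower} is in the spirit of Jarn\'ik \cite{Ja} and Schmidt \cite{Sc}.

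\medskip

{\it Notation:} We put $n=d-1$ and $e(x)=\exp(2\pi ix)$. The gradient and Hessian are $\nabla$ and $\nabla^2$, and $\partial_v=v\cdot\nabla$. The mean value over a set $Q$ is $\av_Q$. We write $f\lesssim g$ for $f=O(g)$, and $f\asymp g$ if also $g\lesssim f$. The number $\eps>0$ is arbitrarily small. Implied constants may depend on $\B$, $\eps$, fixed exponents, the constants in the hypotheses, and the order of any derivative being estimated.

\medskip

{\it Structure of the paper:} Section \ref{heights} bounds mean values of heights, and Section \ref{sums} turns heights into estimates of exponential sums. Section \ref{dets} checks the hypotheses of these estimates for the phase that occurs when $d=4$. The upper bounds are proved in Section \ref{proofs} and the lower bound in Section \ref{example}.

\section{Mean values of heights}\label{heights}

For a lattice $\Lambda\subset\R^{2d}$, let $\hh_j(\Lambda)$ be the reciprocal of the least covolume of a sublattice of rank $j$. Put $\hh_0=1$ and $\hh=\max_j\hh_j$. Minkowski's second theorem \cite{Ca} gives, for $r\ge1$,
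\begin{equation}\label{count}
\hh(\Lambda)\lesssim\#\{v\in\Lambda:|v|\le r\}\lesssim r^{2d}\hh(\Lambda).
\end{equation}
The product of the covolumes of two primitive sublattices is at least that of their intersection and their sum \cite[Lemma 5.6]{EMM}. So if two different primitive sublattices of rank $j$ have covolume at most $\nu$, then
\begin{equation}\label{two}
\nu^{-2}\le\max_{l\ge1}\hh_{j-l}(\Lambda)\hh_{j+l}(\Lambda).
\end{equation}
All our lattices in $\R^{2d}$ have the form $g\Z^{2d}$ with $g$ symplectic. They are isometric to their duals, so $\hh_j=\hh_{2d-j}$. Note also that $\|g^{-1}\|=\|g\|$.

The first lemma passes from a fixed decomposable vector $w=v_1\wedge\dots\wedge v_j\ne0$ to the height.

\begin{lemma}\label{chain}
Let $s>0$. Let $\mathcal P_0,\dots,\mathcal P_J$ be successively finer finite partitions of a box $\Omega$ into boxes, and let $g_i:\Omega\to Sp(2d,\R)$ be continuous. Assume that $g_{i+1}(\omega)g_i(\omega)^{-1}$ is bounded, and that $g_i(\omega)g_i(\omega')^{-1}$ is bounded for $\omega,\omega'$ in the same box of $\mathcal P_i$. Assume also that
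\begin{equation}\label{hyp}
\av_Q|g_{i'}w|^{-s}\lesssim2^{\gamma_j(i'-i)}|g_i(\omega_Q)w|^{-s}
\end{equation}
for all $i\le i'$, all $Q\in\mathcal P_i$ with center $\omega_Q$, and all decomposable $w\in\bigwedge^j\R^{2d}$, $1\le j\le d$. Put $\mathcal A_i=\av_\Omega\hh(g_i\Z^{2d})^s$.
\begin{enumerate}
\item[(a)] If all $\gamma_j=0$, then $\mathcal A_J\lesssim2^{\eps J}\mathcal A_0$. Here \eqref{hyp} is needed only for $i'\le2i$.
\item[(b)] If $0\le\gamma_j<\gamma_d$ for $j<d$, then $\mathcal A_J\lesssim2^{\gamma_dJ}\mathcal A_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may replace $g_i$ on each box of $\mathcal P_i$ by its value at the center. Put $\Lambda_i=g_i\Z^{2d}$ and $a_j(i)=\av_\Omega\hh_j(\Lambda_i)^s$. On each box of $\mathcal P_i$ choose a primitive sublattice of $\Z^{2d}$ realizing $\hh_j(\Lambda_i)$. Either it also realizes $\hh_j(\Lambda_{i+k})$, or \eqref{two} applies in $\Lambda_i$ to it and to a sublattice that does. By \eqref{hyp} and the Cauchy--Schwarz inequality,
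\begin{equation}\label{rec}
a_j(i+k)\le C2^{\gamma_jk}a_j(i)+C_k\sum_{l=1}^{j}\big(a_{j-l}(i)a_{j+l}(i)\big)^{1/2}
\end{equation}
for $1\le j\le d$, with $C$ independent of $k$.

Let $\mu_j=\gamma_d+\eps-\eps'(j-d)^2$, where $\eps'=\eps/(2d^2)$ in (a) and $\eps'=2\eps$ in (b). For small $\eps$ we have $\mu_0>0$ and $\mu_j>\gamma_j$ for $1\le j\le d$. We claim that
\begin{equation}\label{ind}
a_j(i)\le C'2^{\mu_ji}\mathcal A_0\qquad(0\le j\le2d).
\end{equation}
By symmetry only $1\le j\le d$ needs proof. Fix $k$ with $2C2^{\gamma_jk}\le2^{\mu_jk}$ for these $j$, and then $i_0\ge k$ with $2dC_k\le2^{\eps'i_0}$. For $i<i_0+k$ the claim holds if $C'$ is large. Since $\mu_{j-l}+\mu_{j+l}\le2\mu_j-2\eps'$, inequality \eqref{rec} carries it from any $i\ge i_0$ to $i+k$. This proves \eqref{ind}, and (a) follows.

For (b), let $\Delta_i$ be the chosen sublattice of rank $d$. Let $\mathcal E_0=\Omega$, and for $i\ge1$ let $\mathcal E_i$ be the set where $\Delta_i\ne\Delta_{i-1}$. It is a union of boxes of $\mathcal P_i$. On it both sublattices have covolume $O(1/\hh_d(\Lambda_i))$ in $\Lambda_i$, so \eqref{two} gives $\hh_d(\Lambda_i)\lesssim\max_{j\ne d}\hh_j(\Lambda_i)$. Every point lies in some $\mathcal E_i$ with $\Delta_i=\Delta_J$. As $\mu_j\le\gamma_d-\eps$ for $j\ne d$, we get from \eqref{hyp} and \eqref{ind}
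\[
a_d(J)\lesssim\sum_{i=0}^J2^{\gamma_d(J-i)}\av_\Omega\big(1_{\mathcal E_i}\hh_d(\Lambda_i)^s\big)
\lesssim2^{\gamma_dJ}\mathcal A_0\sum_{i\ge0}2^{-\eps i}.
\]
The other ranks are covered by \eqref{ind}.
\end{proof}

For a symmetric matrix $Z$ and a positive diagonal matrix $D$, define the symplectic maps
\[
\bu(Z)(\xi,\eta)=(\xi,\eta+Z\xi),\qquad \ba(D)(\xi,\eta)=(D^{-1}\xi,D\eta).
\]
Then $\ba(D)\bu(Z)=\bu(DZD)\ba(D)$. For scalar matrices we write $\bu_\tau$ and $\ba_R$, and we regard these as elements of $SL_2(\R)$.

\begin{lemma}\label{sl2}
Let $0<s<1$. Fix a finite-dimensional normed representation of $SL_2(\R)$ whose highest weights are at most $m$. For $w\ne0$ and $R\ge1$,
\[
\int_{-1}^1|\ba_R\bu_\tau w|^{-s}d\tau\lesssim(1+R^{sm-2})|w|^{-s}.
\]
There is also $c_0>0$ such that the integral is $O(|w|^{-s})$ whenever all coefficients of $\tau^k$, $k\ge3$, in the polynomial $\bu_\tau w$ have norm at most $c_0|w|$.
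\end{lemma}

\begin{proof}
Keep only the largest irreducible component of $w$, say of highest weight $m'\le m$. We may view it as a polynomial $P(z)$ of degree at most $m'$, with $\ba_R\bu_\tau P(z)=R^{m'}P(\tau+R^{-2}z)$. Let $z_1,\dots,z_k$ be its roots in $|z|\le2$. The norm of a polynomial of bounded degree is comparable to the product of the norms of its linear factors. Hence
\[
|\ba_R\bu_\tau w|\gtrsim|w|\prod_{i=1}^k\max(R^{-1},R|\tau-z_i|).
\]
By H\"older's inequality the integral is $O((1+R^{sk-2})|w|^{-s})$. Under the additional hypothesis $\|P'''\|\lesssim c_0\|P\|$. For small $c_0$ this forces $k\le2$, by compactness and Hurwitz's theorem.
\end{proof}

We shall use Lemma \ref{sl2} on exterior powers of degree $m$, together with the identity
\begin{equation}\label{conj}
\ba_R\bu(\tau A+E)=\diag(A^{-1},I)\,\ba_R\bu_\tau\,\diag(A,I)\,\bu(E).
\end{equation}

\begin{lemma}\label{step}
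Let $0<s<1$, $1\le b\le n$ and $R\ge1$. Let $A(x)$ and $E(x)$ be continuous symmetric $n\times n$ matrices on $[-1,1]^n$, with $A$, $A^{-1}$ and $E$ bounded. Put
\[
D_R=\diag(R,\dots,R,R^b),\qquad
Z=\begin{pmatrix}\tau A(x)+E(x)&x\\x^{\mathsf T}&0\end{pmatrix}.
\]
Then for decomposable $w\in\bigwedge^j\R^{2d}$, $1\le j\le d$,
\[
\int_{[-1,1]^{n}}\int_{-1}^1|\ba(D_R)\bu(Z)w|^{-s}d\tau\,dx\lesssim(1+R^{s(j-1-b)-2})|w|^{-s}.
\]
\end{lemma}

\begin{proof}
Write $\xi=(\xi',\xi_d)$ and $\eta=(\eta',\eta_d)$. Let $e_-$ and $e_+$ be the unit vectors of the $\xi_d$- and $\eta_d$-axes. Let $\mathcal V$ be the $(\xi',\eta')$-space and $\mathcal L\subset\mathcal V$ the $\eta'$-space, and regard $x$ as a vector of $\mathcal L$. Then $\ba(D_R)\bu(Z)=gh_x$, where
\[
h_xe_-=e_-+x,\qquad h_xf=f+(x\cdot\xi'(f))e_+\quad\text{for }f\perp e_-,
\]
and $g$ acts by $\ba_R\bu(\tau A+E)$ on $\mathcal V$ and by $R^{\pm b}$ on $e_\pm$.

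Assume $|w|=1$. We can write $w=(\sigma e_-+v)\wedge w_1$, where $w_1$ is a unit vector representing a $(j-1)$-dimensional subspace $\mathcal W\subset e_-^\perp$, the vector $v$ is orthogonal to $e_-$ and $\mathcal W$, and $\sigma^2+|v|^2=1$. The part of $h_xw$ not involving $e_-$ is
\[
\bar w=h_x\big((v+\sigma x)\wedge w_1\big)=w_0+w_+\wedge e_+,
\]
with $w_0\in\bigwedge^j\mathcal V$ and $w_+\in\bigwedge^{j-1}\mathcal V$. Thus
\begin{equation}\label{parts}
|gh_xw|\ge\max(|gw_0|,R^b|gw_+|).
\end{equation}
Let $\Pi$ be the orthogonal projection onto $\mathcal W^\perp$, and define the affine maps
\[
\ell_1(x)=v+\sigma\Pi x,\qquad \ell_2(x)=(\eta_d+x\cdot\xi')|_{\mathcal W}\in\mathcal W^*.
\]
Then $|\bar w|\asymp|\ell_1(x)|$. The ratio $|w_+|/|\bar w|$ is the norm of the functional $\eta_d$ on the subspace represented by $\bar w$. That subspace contains $h_x\mathcal W$, so
\begin{equation}\label{plus}
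|w_+|\gtrsim|\ell_1(x)|\,|\ell_2(x)|.
\end{equation}
Let $c>0$ be a small constant.

{\bf Case 1.} The map $\xi'|_{\mathcal W}$ has two singular values $\ge c$. The linear part of $\ell_2$ is its transpose, so $\int|\ell_2|^{-2s}dx\lesssim1$. Since $\dim\mathcal W\le\dim\mathcal L$, two of the principal angles between $\mathcal W$ and $\mathcal L$ have sine at least $c$. Hence $\Pi|_{\mathcal L}$ also has two singular values $\ge c$, and $\int|\ell_1|^{-2s}dx\lesssim1$ if $|\sigma|\gtrsim1$. If $|\sigma|$ is small the same bound holds because $|\ell_1|\gtrsim1$. Now \eqref{plus} gives $\int|w_+|^{-s}dx\lesssim1$. By \eqref{parts}, \eqref{conj} and Lemma \ref{sl2}, the double integral is $O(R^{-sb}(1+R^{s(j-1)-2}))$.

{\bf Case 2.} Case 1 fails and $\sup|\ell_1|\ge c$. The subspace represented by $\bar w$ then has an orthonormal basis in which all but at most two vectors satisfy $|\xi'|\lesssim c$. Let $SL_2(\R)$ and the matrices in \eqref{conj} act trivially on $e_+$. The coefficients of $\tau^k$, $k\ge3$, in $\bu_\tau\diag(A,I)\bu(E)\bar w$ are $O(c|\bar w|)$. By \eqref{parts} and the second part of Lemma \ref{sl2}, the double integral is $\lesssim\int|\ell_1|^{-s}dx\lesssim1$.

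{\bf Case 3.} $\sup|\ell_1|<c$. Then $|v|<c$ and $\|\Pi|_{\mathcal L}\|\lesssim c$. So $j=d$ and $w=\pm e_-\wedge w_{\mathcal L}+O(c)$, where $w_{\mathcal L}$ is a unit vector representing $\mathcal L$. The basis vector $e_-\wedge w_{\mathcal L}$ is fixed by $\bu(Z)$, and $\ba(D_R)$ multiplies it by $R^{n-b}\ge1$. The integrand is therefore bounded.
\end{proof}

Now let $A(p)$, $p\in\R^n$, be symmetric and uniformly H\"older continuous with exponent $\alpha\in(0,1]$, with $A$ and $A^{-1}$ bounded. For $0<\lambda\le1$ and $S,L\ge1$ put
\[
Z(\tau,p)=\begin{pmatrix}\tau A(p)&p\\p^{\mathsf T}&0\end{pmatrix},\qquad
\mathcal M_s=\av_\Omega\hh\big(\ba(D)\bu(Z(\tau,p))\Z^{2d}\big)^s,
\]
where $D=\diag(S,\dots,S,L)$ and $\Omega=[\lambda/4,4\lambda]\times[-C,C]^n$ with a fixed $C\ge1$.

\begin{proposition}\label{mean}
Let $1\le b\le n$ and $\alpha(1+b)\le2$. Define $\rho$ by $\rho^{n+b}=\lambda^nS^nL$, and assume
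\begin{equation}\label{range}
1\le\rho^2\le\lambda S^2\le(SL)^\alpha.
\end{equation}
Then $\mathcal M_{1/2}\lesssim\rho^\eps$ if $b\ge n-4$, and $\mathcal M_{1/2}\lesssim\rho^{(n-b)/2-2}$ if $b<n-4$. If $n=3$, $\alpha=b=1$ and $L=\lambda S$, then also $\mathcal M_1\lesssim S^\eps$.
\end{proposition}

\begin{proof}
Put $J=\lfloor\log_2\rho\rfloor$, $S_i=2^{i-J}S$, $L_i=2^{b(i-J)}L$, and
\[
g_i=\ba(\diag(S_i,\dots,S_i,L_i))\,\bu(Z(\tau,p)).
\]
The hypotheses give $1\le\lambda S_i^2\le(S_iL_i)^\alpha$ for $0\le i\le J$. By repeated bisection we obtain partitions $\mathcal P_i$ whose sides are comparable to, and at most, $S_i^{-2}$ in $\tau$ and $(S_iL_i)^{-1}$ in $p$. On a box with center $(\tau_0,p_0)$ write $\tau=\tau_0+\tau'S_i^{-2}$ and $p=p_0+x/(S_iL_i)$. Then $g_{i'}(\tau,p)g_i(\tau_0,p_0)^{-1}$ is the map of Lemma \ref{step} in the variables $(\tau',x)$, with $R=2^{i'-i}$ and
\[
E=\tau_0S_i^2(A(p)-A(p_0))=O(\lambda S_i^2(S_iL_i)^{-\alpha})=O(1).
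\]
So Lemma \ref{chain} applies with $\gamma_j=\max(0,s(j-1-b)-2)$.

It remains to bound $\mathcal A_0$. Put $N=\lambda S_0$. Then $N^nL_0\asymp1$ and $1/S_0\le N\le L_0$, so $N\lesssim1\lesssim L_0$. By \eqref{count} we must count $(x,l,y,z)\in\Z^n\times\Z\times\Z^n\times\Z$ with
\[
|x|\le S_0,\quad|l|\le L_0,\quad|\tau A(p)x+lp+y|\le S_0^{-1},\quad|p\cdot x+z|\le L_0^{-1}.
\]
Choose $(l,y)$ first, and then subtract two solutions with the same $(l,y)$. The count is at most $\mathcal N_1(p)\mathcal N_2(p)$, where
\begin{align*}
\mathcal N_1&=\#\{(l,y):|l|\le L_0,\ |lp+y|\lesssim N\},\\
\mathcal N_2&=\#\{(x,z):|x|\lesssim N^{-1},\ |p\cdot x+z|\le2L_0^{-1}\}.
\end{align*}
Their means over $p$ are $O(1+L_0N^n)$ and $O(1+N^{-n}L_0^{-1})$, and both are $O(1)$. For $s=1/2$ the Cauchy--Schwarz inequality gives $\mathcal A_0\lesssim1$, which proves the first two bounds.

In the last case $\rho=L$ and $N=L_0\asymp1$, so $\mathcal N_1\mathcal N_2$ is bounded. All $\gamma_j$ vanish for $s=1-\eps$, whence $\mathcal M_{1-\eps}\lesssim S^\eps$. The height is always $O(S^4)$ by \eqref{count}, and the bound for $\mathcal M_1$ follows.
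\end{proof}

\section{Estimates of exponential sums}\label{sums}

In this section $\Gamma\subset\R^d$ is a lattice of covolume $1/V$ with dual $\Gamma^*$, and $\Lambda(\Gamma,Z)=\bu(Z)(\Gamma\times\Gamma^*)$. Phases are real and smooth. Weights $G$ are smooth and compactly supported, and they are bounded together with their derivatives.

\begin{lemma}\label{theta}
Let $\Omega$ be an open convex set containing the $c$-neighborhood of $\supp G$, where $c>0$ is fixed. Suppose that the derivatives of $F$ of order at least $3$ are bounded on $\Omega$. Write $\hh(x)=\hh(\Lambda(\Gamma,\nabla^2F(x)))$ and $a=Ge(F)$. Then, for fixed $C$,
\begin{gather}
\Big|\sum_{\gamma\in\Gamma}a(\gamma)\Big|\lesssim V^{1/2}\int_\Omega\hh(x)^{1/2}dx,\label{th1}\\
\sum_{q\in\Gamma,\,|q|\le C}\Big|\sum_{\gamma\in\Gamma}a(\gamma+q)\overline{a(\gamma)}\Big|\lesssim V\int_\Omega\hh(x)\,dx.\label{th2}
\end{gather}
\end{lemma}

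\begin{proof}
Take a smooth $\varphi$ supported in $|x|<c$ with integral $1$. Put $a_x=a\,\varphi(\cdot-x)$, so that $a=\int_\Omega a_x\,dx$. Let $a'$ be $a$ or $a_x$, and let $|q|\lesssim1$. By Taylor's formula, $a'(\gamma+q)\overline{a_x(\gamma)}$ equals $e(\gamma\cdot\nabla^2F(x)q)$ times a function with bounded derivatives supported in $|\gamma-x|<c$. Poisson summation and \eqref{count} give
\begin{align*}
\sum_{|q|\lesssim1}\Big|\sum_\gamma a'(\gamma+q)\overline{a_x(\gamma)}\Big|
&\lesssim V\sum_{|q|\lesssim1}\sum_{\gamma^*\in\Gamma^*}(1+|\nabla^2F(x)q+\gamma^*|)^{-2d-1}\\
&\lesssim V\hh(x).
\end{align*}
For $a'=a_x$ this bounds $|\sum a_x(\gamma)|^2$, which yields \eqref{th1}. For $a'=a$ it yields \eqref{th2}.
\end{proof}

For the rest of the section let $d=4$. Assume that every nonzero vector of $\Gamma^*$ has length at least $\mu\ge1$. By transference \cite{Ca}, $\Gamma$ has a fundamental cell of diameter $O(1/\mu)$. So a rectangular box with sides $\gtrsim1/\mu$ and volume $\nu$ contains $O(V\nu)$ points of $\Gamma$. Let $\supp G$ lie in a fixed ball, and let $F$ have bounded derivatives on the $c$-neighborhood of $\supp G$. For $T\ge1$ put
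\[
\mathcal S=V^{-1}\sum_{\gamma\in\Gamma}G(\gamma)e(TF(\gamma)).
\]
Trivially $\mathcal S=O(1)$. We call $F$ \emph{regular} if the following hold uniformly at all points $x$ of that neighborhood:
\begin{gather}
\max_{|v|=1}|\det\partial_v\nabla^2F(x)|\gtrsim1,\label{R1}\\
\max_{|v|=1}\ \max_{0\le k\le2}|\partial_v^k\det\nabla^2F(x)|\gtrsim1.\label{R2}
\end{gather}

\begin{proposition}[A four-dimensional AB-process]\label{AB}
If $F$ is regular, then $\mathcal S\lesssim T^\eps(T^{2/3}\mu^{-2}+T^{-2/3})$.
\end{proposition}

\begin{proof}
We may decrease $\mu$ so that $\mu\le T^{2/3}$. We may also assume $T\le\mu^3$, since otherwise the bound is trivial. After a partition of unity, $G$ is supported in the middle half of a small cube $\Omega$ with two properties. First, \eqref{R1} holds on $\Omega$ with one vector $v$, parallel to an edge. Second, \eqref{R2} holds on $\Omega$ with one order $k$ and one direction. The latter implies
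\begin{equation}\label{sub}
\vol\{x\in\Omega:|\det\nabla^2F(x)|\le\eta\}\lesssim\eta^{1/2}.
\end{equation}

Put $\Lambda(x,r)=\ba_r\Lambda(\Gamma,T\nabla^2F(x))$. Applying \eqref{th1} after a dilation by $T^{1/3}$, we get
\begin{equation}\label{ABstart}
\mathcal S\lesssim V^{-1/2}T^{2/3}\int_\Omega\hh(\Lambda(x,T^{-1/3}))^{1/2}dx.
\end{equation}
Let $r_*=\max(1/\mu,\mu/T)$, so that $T^{-1/2}\le r_*\le T^{-1/3}$. Put $r_i=2^{i-J}T^{-1/3}$, with $J$ chosen so that $r_*\le r_0<2r_*$.

We apply Lemma \ref{chain}(a) to the lattices $\Lambda(x,r_i)$ on each segment of $\Omega$ parallel to $v$, using intervals of length comparable to, and at most, $(Tr_i^2)^{-1}$. Let $x=x_0+\tau v/(Tr_i^2)$ and $R=2^{i'-i}$. The map taking $\Lambda(x_0,r_i)$ to $\Lambda(x,r_{i'})$ is
\[
\bu\big(O(R^2/(Tr_i^2))\big)\,\ba_R\,\bu(\tau\partial_v\nabla^2F(x_0)).
\]
The first factor is bounded for $i'\le2i$, because $Tr_i^2\ge4^i$. By \eqref{R1}, \eqref{conj} and Lemma \ref{sl2} with $s=1/2$ and $m\le4$, condition \eqref{hyp} holds with all $\gamma_j=0$. So at the cost of a factor $T^\eps$ we may replace $T^{-1/3}$ by $r_0$ in the integral in \eqref{ABstart}.

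To bound $\hh(\Lambda(x,r_0))$ we count $(\gamma,\gamma^*)$ with
\[
|\gamma|\le r_0,\qquad|T\nabla^2F(x)\gamma+\gamma^*|\le1/r_0.
\]
If $T\ge\mu^2$, then $r_0\asymp1/\mu$. There are $O(V\mu^{-4})$ choices of $\gamma$, and $O(1)$ choices of $\gamma^*$ for each. If $T<\mu^2$, then $|\gamma^*|\lesssim Tr_0\asymp\mu$, which leaves $O(1)$ choices of $\gamma^*$. For each of them $\gamma$ lies in a box with sides $\asymp\min(r_0,|\mu\nu_k|^{-1})\gtrsim1/\mu$, where the $\nu_k$ are the eigenvalues of $\nabla^2F(x)$. In both cases
\[
\hh(\Lambda(x,r_0))\lesssim V\mu^{-4}\min(T^2,|\det\nabla^2F(x)|^{-1}).
\]
By \eqref{sub}, its square root has integral $O(V^{1/2}\mu^{-2}\log2T)$. Hence $\mathcal S\lesssim T^{2/3+\eps}\mu^{-2}$.
\end{proof}

\begin{proposition}[A four-dimensional $\mathrm A^2$B-process]\label{AAB}
If $\partial_qF$ is regular, uniformly for all unit vectors $q$, then
\[
\mathcal S\lesssim T^\eps\big((T\mu^{-4})^{2/7}+T^{-2/9}\big).
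\]
\end{proposition}

\begin{proof}
As before we may assume $\mu^{9/4}\le T\le\mu^4$, and also that $\mu$ is large. Then $N=(\mu^4/T)^{1/7}$ lies in $[1,\mu^{1/4}]$. Choose $\asymp N^4$ points of $\Gamma$ of length $O(N/\mu)$, at mutual distances at least $1/\mu$. Average the sum over the shifts by these points and apply the Cauchy--Schwarz inequality. A nonzero difference $q$ of two shifts produces the phase $T|q|F_q$, where $T|q|\ge1$ and
\[
F_q=|q|^{-1}(F(\cdot+q)-F)=\partial_{q/|q|}F+O(\mu^{-3/4}),
\]
with the same error for derivatives. Thus $F_q$ is regular. By the separation of the shifts, the mean of $|q|^{\pm2/3}$ is $O((N/\mu)^{\pm2/3})$. Proposition \ref{AB} gives
\[
|\mathcal S|^2\lesssim N^{-4}+T^\eps\big((TN/\mu)^{2/3}\mu^{-2}+(TN/\mu)^{-2/3}\big).
\]
Since $TN/\mu=\mu^3N^{-6}$ and $\mu\ge N^4$, this is $O(T^\eps N^{-4})$.
\end{proof}

\section{Nonvanishing of $4\times4$ determinants}\label{dets}

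As in M\"uller \cite[Lemma 3]{Mu}, we find a good direction by perturbing the radial one.

\begin{lemma}\label{model}
Let $A$ range over a compact set of definite symmetric $3\times3$ matrices, and let $K$ be a compact subset of $\{(\xi,\zeta)\in\R^3\times\R:\xi\ne0,\ \zeta\ne0\}$. If $\Psi$ is sufficiently close in $C^5$ to $\zeta^2/(2\xi\cdot A\xi)$ on $K$, then $\partial_q\Psi$ satisfies \eqref{R1} and \eqref{R2} on $K$, uniformly for $|q|=1$.
\end{lemma}

\begin{proof}
By compactness and a linear change of variables, it suffices to show that the left sides of \eqref{R1} and \eqref{R2} do not vanish when $\Psi=\zeta^2/|\xi|^2$ and $q=(q',q_4)\ne0$. Put
\[
\ell=\frac{2\xi\cdot q'}{|\xi|^2}-\frac{q_4}{\zeta},\qquad U=\frac{q'-\ell\xi/2}{|\xi|}.
\]
At each point $(\xi,\zeta)$ these are linear coordinates for $q$. Expanding $(\zeta+q_4)^2/|\xi+q'|^2$ in powers of $q$, we find the cubic term
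\[
2\Psi(\xi,\zeta)\big(\ell|U|^2-\ell^3/4\big).
\]
The matrix $B=\nabla^2\partial_q\Psi(\xi,\zeta)$ is the Hessian of this cubic at $q$. The Hessian of $\ell|U|^2-\ell^3/4$ in $(\ell,U)$ is
\[
\begin{pmatrix}-3\ell/2&2U^{\mathsf T}\\2U&2\ell I\end{pmatrix},
\quad\text{with determinant } -4\ell^2(3\ell^2+4|U|^2).
\]
So $\det B$ is $\ell^2$ times a smooth nonvanishing function of $(\xi,\zeta)$. The gradient of $\ell$ never vanishes, since $|\nabla_\xi\ell|=2|q'|/|\xi|^2$ and $\partial_\zeta\ell=q_4/\zeta^2$. This proves \eqref{R2}.

The matrix $B$ is homogeneous of degree $-3$, so it equals its own derivative in the direction $v_0=-(\xi,\zeta)/3$. This gives \eqref{R1} where $\ell\ne0$. Where $\ell=0$, the rank of $B$ is $2$. Choose $v$ with $\partial_v\ell\ne0$. At $(\xi,\zeta)+\sigma v$ the matrix is $B+\sigma\partial_vB+O(\sigma^2)$, and its determinant is $c\sigma^2+O(\sigma^3)$ with $c\ne0$. Its $3\times3$ minors are $O(\sigma)$, so
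\[
\det\partial_{v_0+\sigma v}B=\det(B+\sigma\partial_vB)=c\sigma^2+O(\sigma^3).
\]
This is nonzero for small $\sigma\ne0$.
\end{proof}

\section{Proofs of Theorems \ref{four} and \ref{holder}}\label{proofs}

We first reduce both theorems to exponential sums. Let $t$ be large. By a partition of unity it suffices to count the points $k\in t\B\cap\Z^d$ with a weight $\chi(k/t)$, where $\chi\ge0$ is smooth and has small support. If the support lies inside $\B$, Poisson summation gives an error $O(1)$. Otherwise we may permute and reflect the coordinates so that $\B$ agrees on $\supp\chi$ with $\{(u,u_d):u_d\le f(u)\}$. As the support is small, $f$ can be taken to be defined on $\R^n$, quadratic outside a compact set, with $\nabla^2f$ uniformly negative definite.

For Theorem \ref{holder} we smooth $f$ at a scale $\theta$, a negative power of $t$ to be chosen, and we put $\delta=t\theta^{2+\alpha}$. We use a compactly supported mollifier whose moments of orders $1$ and $2$ vanish. The result $f_\theta$ differs from $f$ by $O(\delta/t)$. So the weighted count lies between those for $g=f_\theta\pm C\delta/t$, and the corresponding weighted volumes differ by $O(t^n\delta)$. The Hessian of $g$ is uniformly definite and uniformly $\alpha$-H\"older, and
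\begin{equation}\label{gder}
\partial^\nu g=O(\theta^{2+\alpha-|\nu|})\qquad(|\nu|\ge3).
\end{equation}
For Theorem \ref{four} we take $g=f$ and $\theta=1$, and $\delta$ is a free parameter. In both cases we shall have $1/t\le\delta\le1$.

Let $\psi(y)=y-\lfloor y\rfloor-1/2$. We use the Euler--Maclaurin formula in the last variable. We then use the midpoint rule for the $C^2$ function $\int_{-\infty}^{g(u)}\chi(u,u_d)du_d$. The weighted remainder for $g$ becomes
\[
-\sum_{m\in\Z^n}\chi\big(m/t,g(m/t)\big)\psi(tg(m/t))+O(t^{n-1}).
\]
There are fixed $k_1,k_2\in C_0^\infty(-1/2,1/2)$ with
\[
\Big|\psi(y)+\sum_{h\ne0}\frac{k_1(\delta h)}{2\pi ih}e(hy)\Big|\le\delta\sum_hk_2(\delta h)e(hy).
\]
Indeed, take $k_1$ even with $k_1(0)=1$. The left side is then at most $\sum_{k\in\Z}K(|y-k|/\delta)$, where $K(r)=\int_{|s|\ge r}|\widehat{k_1}(s)|ds$. A majorant of $K(|\cdot|)$ is the convolution of $K(|\cdot|-1)$ with a function $\ge1_{[-1,1]}$ whose Fourier transform lies in $C_0^\infty(-1/2,1/2)$. Let $k_2$ be the Fourier transform of this majorant.

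After a smooth dyadic decomposition in $h$, we find that $P_\B(t)$ is bounded by $O(t^n\delta)$ plus, for each power of two $1\le H\le1/\delta$, a bounded number of terms $|E_H|$, where
\[
E_H=\frac1H\sum_{h\in\Z}\sum_{m\in\Z^n}W\Big(\frac mt,\frac hH\Big)e\big(htg(m/t)\big).
\]
Here $W(u,v)$ is supported in $|u|\lesssim1$, $1/2\le v\le2$, and $\partial_u^\nu\partial_v^kW=O(\theta^{-|\nu|})$.

Put $\lambda=H/t$. The map $u\mapsto p=\nabla g(u)$ is a bi-Lipschitz bijection of $\R^n$. With $A(p)=\nabla^2g(u)$ and $\tau=h/t$, the Hessian of $htg(m/t)$ in $(m,h)$ is the matrix $Z(\tau,p)$ of Proposition \ref{mean}.

\begin{proof}[Proof of Theorem \ref{holder}]
Put $S=t\theta$, $L=t/S^2$ and $b=\min(n,2/\alpha-1)$. We choose $\theta$ so that
\begin{align*}
S&=t^{\frac{1+2\alpha}{d+1+2\alpha}},&\delta&=(S^nL)^{-1/2}=t^{\beta(d,\alpha)-1}&&\text{if }(d-4)\alpha\le2,\\
S&=t^{\frac1{b+2}},&\delta&=t^{-1},\quad L=S^b&&\text{if }(d-4)\alpha>2.
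\end{align*}
These two cases correspond to $b\ge n-4$ and $b<n-4$. In both, $1\le L\le S^n$. Since $SL=1/\theta$, the inequalities $H\le1/\delta\le t$ read
\begin{equation}\label{par}
\lambda S^2\le(SL)^\alpha\le S^2.
\end{equation}
Define $\rho$ by $\rho^{n+b}=\lambda^nS^nL$.

{\bf Case 1.} $\rho<1$. Fix $h$ and cut the sum over $m$ smoothly into pieces of length $S'=\min(S,\lambda^{-1/2})$, as in Lemma \ref{theta}. At this scale the derivatives of the phase of order at least $2$ are bounded, by \eqref{gder} and $H\delta\le1$. Poisson summation bounds the sum over $m$ by a constant times
\[
t^n\int_{|p|\lesssim1}\sum_{y\in\Z^n}(1+S'|hp-y|)^{-n-1}dp\lesssim(t/S')^n.
\]
Hence
\begin{equation}\label{low}
E_H\lesssim t^n(\lambda^{n/2}+S^{-n})\lesssim t^n(S^nL)^{-1/2}.
\end{equation}

{\bf Case 2.} $\rho\ge1$. We check \eqref{range}. Only $\rho^2\le\lambda S^2$ needs proof, and it is equivalent to $\rho^{n-b}\le S^n/L$. This is clear if $b=n$. Otherwise put $\rho_1=(SL)^{\alpha/2}$, so that $\rho_1^{1+b}=SL$. By \eqref{par},
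\[
S^n/L=S^{n+1}\rho_1^{-1-b}\ge\rho_1^{n-b},\qquad
\rho^{n+b}\le\rho_1^{2n}L/S^n\le\rho_1^{n+b},
\]
and the claim follows. In particular $\lambda S^2\ge1$, that is, $L\le H$.

In the variables $(m/S,h/L)$ the weight has bounded derivatives. The derivatives of the phase of order at least $3$ are $O(H\delta+LS^2/t)=O(1)$. So \eqref{th1} applies with $V=S^nL$ and gives
\begin{equation}\label{high}
E_H\lesssim t^n(S^nL)^{-1/2}\mathcal M_{1/2}.
\end{equation}

We now sum over $H$. If $b\ge n-4$, then \eqref{low}, \eqref{high} and Proposition \ref{mean} give $E_H\lesssim t^{n+\eps}\delta$ for every $H$, as required. If $b<n-4$, then $\rho=S\lambda^{n/(n+b)}$. In Case 2 we obtain, for some $c>0$,
\[
E_H\lesssim t^nS^{-(n+b)/2}\rho^{(n-b)/2-2}=t^{n-1}(H/t)^c.
\]
The sum of these bounds is $O(t^{n-1})$. The terms in Case 1 contribute $O(t^nS^{-(n+b)/2}\log t)$. This is also $O(t^{n-1})$, because $(n+b)/2>b+2$.
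\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
Take $\delta=t^{-41/55}$, so that $t^3\delta=t^{124/55}$. We must show $E_H\lesssim t^{124/55+\eps}$. We shall use the second derivative test \cite[Proposition 2.4]{Guo}: if $G$ is supported in a fixed ball, $G$ and $F$ have bounded derivatives, and $|\det\nabla^2F|\gtrsim1$ on a larger ball, then
\begin{equation}\label{B}
\sum_{m\in\Z^3}G(m/t)e(TF(m/t))\lesssim T^{3/2}+t^3T^{-3/2}.
\end{equation}
For $H\le t^{1/2}$ it gives $E_H\lesssim t^{9/4}$, which suffices. For $t^{1/2}<H\le t^{41/55}$ put
\[
S=(t^2/H)^{1/3},\qquad L=t/S^2=\lambda S,\qquad\kappa=L^{4/9}.
\]
Then $1\le L\le t^{9/55}$, $\kappa\le t^{4/55}$ and $\lambda\le t^{-14/55}$.

{\bf Step 1.} We apply an A-process with shifts of size $S$ in $m$, smoothly weighted, and shifts of size at most $\kappa L$ in $h$. Let $a(m,h)$ be the summand in $E_H$, and put
\[
\Sigma(x,l)=\frac1{t^3H}\sum_{m,h}a(m,h+l)\overline{a(m-x,h)}.
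\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{A}
|E_H|^2\lesssim\frac{t^6}{S^3\kappa L}\,\mathcal R,\qquad
\mathcal R=\sum_{|l|\le\kappa L}\Big|\sum_{x\in\Z^3}\omega(x/S)\Sigma(x,l)\Big|,
\end{equation}
where $\omega$ is even, is supported in the unit ball and has bounded derivatives. The factor in front of $\mathcal R$ equals $t^{9/2}L^{1/18}\le t^{248/55}$. So it suffices to prove $\mathcal R\lesssim t^\eps$.

Let $C_0$ be a large constant. Since $HS^3/t^2=LS^2/t=1$, Lemma \ref{theta} applies in the variables $(m/S,h/L)$. By \eqref{th2} and Proposition \ref{mean}, the terms with $|l|\le C_0L$ contribute $O(\mathcal M_1)=O(t^\eps)$.

By symmetry we may now assume $C_0L<l\le\kappa L$. For fixed $h$ the phase of $\Sigma(x,l)$ is $tl(f(u)+O(1/C_0))$, where $u=m/t$, with the same error for derivatives. So \eqref{B} gives $\Sigma(x,l)\lesssim(l/t)^{3/2}$. The terms with $|x|\lesssim1/\lambda$ therefore contribute
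\[
\lesssim\lambda^{-3}(\kappa L)^{5/2}t^{-3/2}=\kappa^{5/2}L^{-2}\le1.
\]
We split the remaining $x$ smoothly into dyadic ranges $|x|\asymp X$, with $1/\lambda\le X\lesssim S$. Call the corresponding sum over $x$ in \eqref{A} $\mathcal R(X,l)$.

{\bf Step 2.} We apply a B-process. By Poisson summation, $\Sigma(x,l)$ is the sum over $(y,z)\in\Z^3\times\Z$ of
\begin{equation}\label{int}
\iint W(u,v+l/H)\overline{W(u-x/t,v)}\,e(\Phi)\,du\,dv,
\end{equation}
where
\[
\Phi=t(lf(u)-y\cdot u)+Hv\big(tf(u)-tf(u-x/t)-z\big).
\]
Integration by parts restricts us to $|y|\lesssim l$ and $|z|\lesssim X$, with an error smaller than any power of $t$. Put
\[
\phi=\lambda X/l,\qquad T=tl\phi^2=HX\phi.
\]
Since $\lambda X\ge1$ and $l\le t^{13/55}$, we have
\begin{equation}\label{sizes}
1/l\le\phi\lesssim1/C_0,\qquad T\ge t/l\ge t^{1/2},\qquad X\phi\ge1/(\lambda l)\ge1.
\end{equation}

Fix $y$. Put $p_0=y/l$, define $u_0$ by $\nabla f(u_0)=p_0$, and let $A=\nabla^2f(u_0)$. Substitute
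\[
u=u_0+\phi w,\qquad x=X\xi,\qquad z=p_0\cdot x+X\phi\,\zeta.
\]
For large $|w|$ we have $|\nabla_w\Phi|\gtrsim T|w|$, while the higher $w$-derivatives are $O(T)$. For bounded $w$ and large $|\zeta|$ we have $|\partial_v\Phi|\gtrsim T$. So, again with a negligible error, we may insert a smooth cutoff to $|w|\lesssim1$ and assume $|\zeta|\lesssim1$. These bounds do not depend on $C_0$. On bounded sets Taylor's formula gives
\[
\Phi=\Phi_0+T\big(\tfrac12w\cdot Aw+v(\xi\cdot Aw-\zeta)+O(\phi+l/H)\big).
\]
Here $\Phi_0=t(lf(u_0)-y\cdot u_0)$ does not depend on $(x,z)$, and the error bound also holds for derivatives in $(w,v,\xi,\zeta)$.

The quadratic polynomial in $(w,v)$ in this formula has Hessian determinant $-(\xi\cdot A\xi)\det A$, of absolute value $\asymp1$. Its critical point is $w=-v\xi$, $v=-\zeta/(\xi\cdot A\xi)$, and its critical value is $\zeta^2/(2\xi\cdot A\xi)$. For large $C_0$ and $t$, the method of stationary phase \cite[Theorems 7.7.5 and 7.7.6]{Ho} shows that \eqref{int}, multiplied by the weight in $x$, equals
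\begin{equation}\label{sp}
\phi^3T^{-2}e(\Phi_0)\big(G(\xi,\zeta)e(T\Psi(\xi,\zeta))+O(T^{-1})\big).
\end{equation}
The weight $G$ has bounded derivatives. It is supported where $|\xi|\asymp|\zeta|\asymp1$, because $v\asymp1$ on the support of $W$. Moreover
\[
\Psi=\frac{\zeta^2}{2\xi\cdot A\xi}+O(\phi+l/H),
\]
with the same error for derivatives. We fix $C_0$ so large that Lemma \ref{model} applies on a fixed neighborhood of $\supp G$.

{\bf Step 3.} We keep $(y,l)$ fixed and sum \eqref{sp} over $(x,z)\in\Z^4$. The point $(\xi,\zeta)$ runs through a lattice $\Gamma_y$ of covolume $1/V$, where $V=X^4\phi$. Its dual is
\[
\Gamma_y^*=\{(X(k+cp_0),X\phi c):k\in\Z^3,\ c\in\Z\}.
\]
Let $\mu_y$ be the length of a shortest nonzero vector of $\Gamma_y^*$. Then $\mu_y\ge1$ by \eqref{sizes}, and Proposition \ref{AAB} gives
\begin{equation}\label{RX}
\mathcal R(X,l)\lesssim t^\eps\phi^3T^{-2}V\sum_{|y|\lesssim l}\big((T\mu_y^{-4})^{2/7}+T^{-2/9}\big).
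\end{equation}

Suppose that $\mu_y\le V^{1/4}/Y$ with $Y\ge2$. Then there are $c$ and $k$ with
\[
1\le c\le\frac{\phi^{-3/4}}{Y},\qquad|k|\lesssim c,\qquad
\Big|\frac yl+\frac kc\Big|\le\frac{\phi^{1/4}}{Yc}.
\]
The last radius is at least $\phi\ge1/l$. So each $c$ accounts for $O(l^3\phi^{3/4}Y^{-3})$ values of $y$, and there are $O(l^3Y^{-4})$ such $y$ in all. Summing over dyadic $Y$, we get $\sum_y\mu_y^{-8/7}\lesssim l^3V^{-2/7}$. Now \eqref{RX} becomes
\[
\mathcal R(X,l)\lesssim t^\eps\,\frac{X^4l}{t^2}\Big(\Big(\frac H{X^3}\Big)^{2/7}+\Big(\frac{tl}{H^2X^2}\Big)^{2/9}\Big).
\]
We sum over dyadic $X\lesssim S$ and over $l\le\kappa L$. Since $S^4L^2=t^2$, $H/S^3=\lambda^2$ and $HS=tL$, the total is
\[
\lesssim t^\eps\kappa^2\big(\lambda^{4/7}+(\kappa/(tL))^{2/9}\big)
\le t^{\eps+8/55}\big(t^{-8/55}+t^{-2/9}\big)\lesssim t^\eps.
\]
Thus $\mathcal R\lesssim t^\eps$, and the theorem follows.
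\end{proof}

{\it Remark:} Step 1 needs the mean of the height itself, whereas Theorem \ref{holder} needs only the mean of its square root. For $d=5$ and $b=1$, Lemma \ref{step} gives no growth only when $s\le2/3$. So this argument does not carry over directly to dimension five.

\section{Proof of Theorem \ref{lower}}\label{example}

We describe a body by its gauge function $\varrho$, which is homogeneous of degree $1$ and satisfies $\B=\{\varrho\le1\}$. Norms of gauges are taken on the unit sphere. Put $\gamma=nd/(d+1+\alpha)=d-2+\beta_*(d,\alpha)$.

\begin{lemma}\label{perturb}
Let $\B$ be a smooth body and let $\eta>0$. For every large $t$ there is a smooth body $\B'$, with gauge within $\eta$ of $\varrho$ in $C^{2,\alpha}$, such that $t\partial\B'$ contains at least $c(\B,\eta)t^\gamma$ lattice points, where $c(\B,\eta)>0$.
\end{lemma}

\begin{proof}
Put $\delta=c_1t^{\gamma-n}$ and $S=(c_2/\delta)^{1/n}$, with small constants $c_1,c_2$. Then $S\to\infty$ and $S/t\to0$. The shell $\mathcal K=\{|\varrho-t|\le\delta\}$ has volume $\asymp t^n\delta$.

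Let $0<|k|\le S$ and $|r-t|\le\delta$. On $\partial\B$ the function $x\mapsto(\varrho(rx+k)-r)/|k|$ is within $O(S/t)$ in $C^1$ of $\nabla\varrho(x)\cdot k/|k|$. By the curvature condition, $0$ is a regular value of the latter function, uniformly in $k$. Hence
\[
\vol(\mathcal K\cap(\mathcal K-k))\lesssim t^n\delta^2/|k|.
\]
Average over $x_0\in[0,1]^d$. The mean number of lattice points in $\mathcal K+x_0$ is $\asymp t^n\delta$. The mean number of pairs of distinct such points at distance at most $S$ is $O(t^n\delta^2S^n)=O(c_2t^n\delta)$. Fix $c_2$ small and delete one point from each pair. For some $x_0$ there remain $\gtrsim t^n\delta=c_1t^\gamma$ lattice points $m$ at mutual distances greater than $S$.

The gauge $\varrho_1$ of $\B+x_0/t$ is within $O(1/t)$ of $\varrho$ in $C^3$, and $\varrho_1(m/t)=1+O(\delta/t)$. The directions $m/|m|$ are at mutual distances $\gtrsim S/t$. On the sphere, add to $\varrho_1$ disjointly supported smooth bumps of radius $\asymp S/t$ and height $O(\delta/t)$, so that the new gauge equals $1$ at every $m/t$. The $C^{2,\alpha}$ norm of this correction is
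\[
\lesssim(\delta/t)(t/S)^{2+\alpha}\lesssim t^{1+\alpha}\delta^{(d+1+\alpha)/n}\le c_1.
\]
If $c_1$ is small, the new gauge is within $\eta$ of $\varrho$ and defines a body.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
In Lemma \ref{perturb}, the function $P_{\B'}$ jumps by at least $c(\B,\eta)t^\gamma$ at $t$. So for large $t$ there is $t'$ near $t$ such that $t'\partial\B'$ contains no lattice point and $|P_{\B'}(t')|>(t')^\gamma/\log t'$. This inequality persists under all sufficiently small uniform changes of the gauge.

Start from the unit ball and apply the lemma repeatedly, with $t\to\infty$. Choose the successive values of $\eta$ to decrease so fast that the gauges converge in $C^{2,\alpha}$, stay close to that of the ball, and retain in the limit every inequality already obtained. The limit is the required body.
\end{proof}

\end{document}
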